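\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Failure of unique continuation]
{From amplified wave packets to the failure of unique continuation for the Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq1$ we construct a nonzero solution $u\in C_0^\infty(\R^{n+1})$ of
$|(i\partial_t+\Delta)u|\leq|Vu|$ whose potential belongs to all the spaces $L_t^pL_x^q$ with $2/p+n/q>2$.
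Hence the exponent $(n+2)/2$ in the unique continuation theorem of Kenig and Sogge is optimal,
and so is the critical line in its mixed norm extensions.
We also construct a smooth time-periodic solution which stays in the unit ball for all times, and whose potential
lies in the scaling-critical parabolic Kato and Fefferman-Phong classes with vanishing local norms.
For first order terms scaling does not predict the answer:
unique continuation fails with a coefficient that belongs to $L^p_{\rm loc}$ for every $p<\infty$.
All the examples come from one iteration, in which errors are concentrated on short time intervals
and then absorbed by fast wave packets.
\end{abstract}

\maketitle

\section{Introduction and main results}

A harmonic function on a connected domain is determined by its values on any open subset.
This rigidity survives a lower order perturbation of the Laplacian, provided the perturbation is not too singular.
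For $|\Delta u|\leq|Vu|$ in $\R^n$, $n\geq3$, the borderline in the Lebesgue scale is known exactly.
Jerison and Kenig \cite{JK} proved unique continuation for $V\in L^{n/2}_{\rm loc}$, and Koch and Tataru \cite{KT1}
found compactly supported solutions with $V\in L^q$ for any $q<n/2$.

This paper locates the corresponding borderline for the time-dependent Schr\"odinger equation.
As usual, we allow complex potentials and consider the inequality
\begin{equation}\label{ineq}
|Pu(x,t)|\leq|V(x,t)u(x,t)|,\qquad P=i\partial_t+\Delta,\quad (x,t)\in\R^n\times\R.
\end{equation}

\begin{defn}
We say that unique continuation from a half-space \emph{fails} for a class of potentials if,
for some $V$ in the class, \eqref{ineq} has a nonzero Schwartz solution which vanishes on a half-space of $\R^{n+1}$.
\end{defn}

The positive theory begins with Kenig and Sogge \cite{KS}.
They proved unique continuation from a half-space for $V\in L^{(n+2)/2}(\R^{n+1})$ by means of the Carleman estimate
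\[
\big\|e^{\langle(x,t),\nu\rangle}u\big\|_{L^{\frac{2(n+2)}{n}}}\leq
C\big\|e^{\langle(x,t),\nu\rangle}Pu\big\|_{L^{\frac{2(n+2)}{n+4}}},\qquad\nu\in\R^{n+1}.
\]
Ionescu and Kenig \cite{IK} and Lee and Seo \cite{LS} extended this theory to $V\in L_t^pL_x^q$ on the scaling-critical line
$2/p+n/q=2$, with restrictions at the endpoints.
Koch and Tataru \cite{KT2} obtained a local version across strongly pseudoconvex surfaces.
Seo \cite{S1,S2} treated potentials with a small time-independent majorant in a Fefferman-Phong class or,
under an $A_2$ condition, in any class that satisfies a weighted resolvent estimate.

None of these results goes beyond the critical line. Scaling shows that the Carleman estimates cannot do so,
but it does not show that unique continuation is false there.
Stationary solutions taken from \cite{KN,KT1} give counterexamples only for $q<n/2$ or $q=1$, and none when $n=1$.
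The examples of Lascar and Zuily \cite{LZ} have smooth potentials and concern surfaces that are not pseudoconvex.
Those of D'Ancona, Pierfelice and Visciglia \cite{DPV} have supercritical potentials but concern Strichartz estimates.
To our knowledge it has been open whether unique continuation holds for $V\in L^p(\R^{n+1})$ with $n/2<p<(n+2)/2$.
Our first theorem settles the whole supercritical range with a single example.

\begin{thm}\label{thm1}
Let $n\geq1$. There are a nonzero $u\in C_0^\infty(\R^{n+1})$ and a potential $V$ such that \eqref{ineq} holds and
\[
V\in L_t^pL_x^q(\R^{n+1})\quad\text{for all }1\leq p,q\leq\infty\text{ with }\frac2p+\frac nq>2.
\]
In particular, $V\in L^p(\R^{n+1})$ for all $1\leq p<(n+2)/2$.
\end{thm}

Extinction in finite time is the easy part of this statement.
The difficulty is to confine a solution in space at every instant, and our next theorem isolates this phenomenon.
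It also reaches classes which are critical for the scaling.

Write $\T=\R/2\pi\Z$, let $G_\tau$ be the heat kernel, and let
$Q_\varrho=\{|x-x_0|<\varrho,\ |t-t_0|<\varrho^2\}$ be a parabolic cylinder with arbitrary center. Put
\begin{align*}
\|V\|_{\mathcal L^{p},\delta}&=\sup_{Q_\varrho,\ \varrho\leq\delta}\varrho^2\bigg(\varrho^{-n-2}\int_{Q_\varrho}|V|^p\,dxdt\bigg)^{1/p},\\
\|V\|_{\mathcal K,\delta}&=\sup_{x,t}\int_{|t'-t|<\delta}\int_{\R^n}G_{|t-t'|}(x-y)|V(y,t')|\,dydt'.
\end{align*}
These are the local norms of the parabolic Fefferman-Phong and Kato classes (cf.\ \cite{BBCRV,Zh}).
Their time-independent versions are classical settings for elliptic unique continuation:
see Chanillo and Sawyer \cite{CS} for the former with $p>(n-1)/2$, and Sawyer \cite{Saw} for the latter with $n\leq3$.

\begin{thm}\label{thm2}
Let $n\geq1$. There is $U\in C^\infty(\R^n\times\T)$, supported in $|x|\leq1$ and with $|U|\geq1/2$ for $|x|\leq1/4$,
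which satisfies \eqref{ineq} with a potential $V$ supported in $|x|\leq1$ such that
\begin{itemize}
\item[(i)] $V\in L^p(\T;L^q(\R^n))$ whenever $1\leq p,q\leq\infty$ and $2/p+n/q>2$;
\item[(ii)] $\lim_{\delta\to0}\|V\|_{\mathcal L^{p},\delta}=0$ for every $1\leq p<(n+2)/2$;
\item[(iii)] $\lim_{\delta\to0}\|V\|_{\mathcal K,\delta}=0$;
\item[(iv)] $\sup_t\|V(\cdot,t)\|_{L^{n/2,\infty}}<\infty$ if $n\geq3$.
\end{itemize}
\end{thm}

At $p=(n+2)/2$ the condition in (ii) implies $V\in L_{\rm loc}^{(n+2)/2}$.
Thus, in contrast with the time-independent theory, no parabolic Fefferman-Phong class
larger than the Lebesgue class is admissible.

We turn to first order terms. For the Laplacian, Wolff \cite{W} proved unique continuation for
$|\Delta u|\leq|Vu|+W|\nabla u|$ with $W$ in the scaling-critical space $L^n_{\rm loc}$.
For the Schr\"odinger operator, bounded $W$ are allowed across strongly pseudoconvex surfaces (see \cite{I,LZ}),
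and scaling suggests that $W\in L^{n+2}_{\rm loc}$ should be enough. It is not.

\begin{thm}\label{thm3}
Let $n\geq1$. There are a nonzero $U\in C^\infty(\R^n\times\T)$ supported in $|x|\leq1$, a constant $C$,
and a function $W$ of $t$ alone such that
\[
|PU|\leq C|U|+W(t)|\nabla_xU|,\qquad W\in L^p(\T)\quad\text{for every }p<\infty.
\]
\end{thm}

No such solution exists when $W$ is bounded (Remark \ref{bdd}).
The following consequence shows that both the global theorem and the local theorem across spheres in \cite{S2}
break down in the classes above.

\begin{cor}
Let $1\leq p,q\leq\infty$, $2/p+n/q>2$ and $\varepsilon>0$.
Unique continuation from a half-space fails for the class $\|V\|_{L_t^pL_x^q}<\varepsilon$, whatever the half-space,
and a solution may vanish outside a sphere in $\R^{n+1}$ although its support meets the sphere.
Unique continuation from a half-space also fails for the potentials satisfying {\rm(i)--(iv)}.
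\end{cor}

\begin{proof}
Replacing $u$ in Theorem \ref{thm1} by $u(\lambda x,\lambda^2t)$ multiplies the norm of $V$ by $\lambda^{2-2/p-n/q}$,
which tends to $0$ as $\lambda\to\infty$. Now translate the solution, and consider a smallest ball containing its support.
For the last assertion use $U/\cosh t$, which solves \eqref{ineq} with the potential $|V|+1_{\{|x|\leq1\}}$.
\end{proof}

Let us describe the method. As in \cite{KT1}, we start from an approximate solution and remove its error in infinitely many steps,
enlarging the support slightly each time. In the elliptic case the error is concentrated on small balls.
For the Schr\"odinger equation this is too expensive, because the balls must persist in time.
We concentrate the error on short time intervals instead.
During each interval a very fast wave packet sweeps over the error, so that the error becomes a small multiple of the solution.
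The packet is created from a tiny seed by a potential that acts in a very small region of space-time,
and it is disposed of near the origin, where the solution is large.
The singular part of the potential is spent only on creating packets, and the seeds are the main errors of the next step.

The paper is organized as follows. Section \ref{sec2} contains the concentration of errors and Section \ref{sec3} the wave packets.
The iteration is carried out in Section \ref{sec4}. Theorems \ref{thm1} and \ref{thm2} are deduced in Section \ref{sec5},
and Theorem \ref{thm3} in Section \ref{sec6}. Section \ref{sec7} lists what we do not prove.

\smallskip

The letters $C$ and $c$ denote positive constants which may change from line to line.
They never depend on the parameters $\Lambda$, $T$, $R$ below, or on the step of the iteration.

\section{Concentration of errors in time}\label{sec2}

We first fix the scales. For a large parameter $\Lambda$, put
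\[
L=\log\Lambda,\qquad \ell=\Lambda^{-1/4},\qquad r=e^{-L^2},\qquad\theta=e^{-L^3},\qquad\Lambda'=r^{-3}.
\]
Primes denote the quantities attached to $\Lambda'$, so that $r'=e^{-9L^4}$ and $\theta'=e^{-27L^6}$.
For each fixed $C$ and all large $\Lambda$,
\begin{equation}\label{scales}
\Lambda^C\leq r^{-1},\qquad r^{-C}\leq\theta^{-1/2},\qquad\theta'\leq\theta^C,\qquad r^{-C}e^{-\Lambda^{1/6}}\leq(\theta')^5.
\end{equation}

Smoothness is measured by the Gevrey norms
\[
[f]_{\rho,E}=\sup_{\alpha}\frac{\rho^{|\alpha|}}{(|\alpha|!)^2}\sup_E|\partial_{x,t}^\alpha f|,\qquad0<\rho\leq1,
\]
where $E$ is omitted if it is the whole domain. These norms increase with $\rho$.
Leibniz' rule and the inequality $(j+k)!\leq2^{j+k}j!k!$ give, on any set $E$,
\begin{equation}\label{gev}
[fg]_\rho\leq3[f]_\rho[g]_\rho,\qquad[\partial^\beta f]_{\rho/4}\leq(4/\rho)^{|\beta|}(|\beta|!)^2[f]_\rho.
\end{equation}
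All cutoff functions are obtained from a fixed Gevrey bump by convolution and scaling.
Thus a cutoff $\chi$ with transition width $\delta\leq1$ satisfies $0\leq\chi\leq1$ and $[\chi]_{c\delta}\leq C$.

The next proposition moves an error onto a sparse periodic set of times, without enlarging its support.
It is a summation formula of Euler-Maclaurin type.
Its first term is the temporal corrector used by Cheskidov and Luo \cite{CL} in convex integration.

\begin{prop}\label{conc}
Let $\Lambda$ be large. Assume that $\frac12\Lambda^{-8}\leq h\leq\Lambda^{-8}$, $2\pi/h\in\Z$, $r^3\leq w\leq h/4$ and $\tau\in\R$.
If $f\in C^\infty(\R^n\times\T)$ and $[f]_{\Lambda^{-3}}\leq\sigma$, then
\[
f+Pv=g+e,
\]
where $v,g,e\in C^\infty(\R^n\times\T)$ are supported in $\supp f$, the function $g$ vanishes unless
$\operatorname{dist}(t,\tau+h\Z)\leq w$, and
\[
[v]_{r^5}\leq\sigma,\qquad|g|\leq\sigma r^{-3},\qquad[e]_{r^5}\leq\sigma e^{-\Lambda^{1/6}}.
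\]
\end{prop}

\begin{proof}
Let $\Psi(t)\geq0$ be $h$-periodic with mean $1$, supported within distance $w$ of $\tau+h\Z$, and such that $[\Psi]_{cw}\leq Ch/w$.
Put $\Phi_0=1$. Given $\Phi_m$, let $c_m$ be its mean and define the $h$-periodic function
\[
\Phi_{m+1}(t)=\int_0^t(\Phi_m-c_m\Psi)\,dt'.
\]
Then $\sup|\Phi_{m+1}|\leq2h\sup|\Phi_m|$, so that $|c_m|\leq\sup|\Phi_m|\leq(2h)^m$.
With $\rho=r^5$ we have $\rho(1+[\Psi]_\rho)\leq h$ and
\[
[\Phi_{m+1}]_\rho\leq\max\big\{(2h)^{m+1},\ \rho\big([\Phi_m]_\rho+|c_m|[\Psi]_\rho\big)\big\}.
\]
Hence $[\Phi_m]_\rho\leq(2h)^m$ by induction.

Set $f_m=(iP)^mf$. The definition of $\Phi_{m+1}$ gives
\[
\Phi_mf_m+P(i\Phi_{m+1}f_m)=c_m\Psi f_m+\Phi_{m+1}f_{m+1}.
\]
Summing over $0\leq m<M:=\lfloor\Lambda^{1/4}\rfloor$, we obtain the required identity with
\[
v=i\sum_{m<M}\Phi_{m+1}f_m,\qquad g=\Psi\sum_{m<M}c_mf_m,\qquad e=\Phi_Mf_M.
\]
By \eqref{gev}, $[f_m]_\rho\leq(C\Lambda^6M^4)^m\sigma\leq(C\Lambda^7)^m\sigma$ for $m\leq M$.
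Therefore $(2h)^m[f_m]_\rho\leq4^{-m}\sigma$. It follows that $[v]_\rho\leq8h\sigma$, $|g|\leq2\sigma\Psi$ and
$[e]_\rho\leq3\cdot4^{-M}\sigma$, which proves the bounds.
\end{proof}

Very small remainders will be removed by solving the equation exactly.
We use a shifted lattice for this, as H\"ahner \cite{H} did for the Faddeev operator.

\begin{lem}\label{solve}
If $e\in C^\infty(\R^n\times\T)$ is supported in $|x|\leq1$, there is a smooth solution of $Pv=e$ on $\{|x|\leq2\}\times\T$
with $[v]_{\rho/4}\leq C\rho^{-n-1}[e]_\rho$.
\end{lem}

\begin{proof}
Expand $e$ on $(-\pi,\pi)^n\times\T$ in the orthogonal basis $e^{i(\xi\cdot x+\omega t)}$, where
$\omega\in\Z$ and $\xi\in\Z^n+(\frac12,0,\dots,0)$. On this lattice $|\omega+|\xi|^2|\geq1/4$,
so we may define $v$ by dividing the coefficients by $-\omega-|\xi|^2$.
This operation commutes with derivatives. By Cauchy-Schwarz, $\sup|\partial^\alpha v|\leq C\|\partial^\alpha e\|_{C^{n+1}}$,
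and \eqref{gev} completes the proof.
\end{proof}

\section{Amplified wave packets}\label{sec3}

Our packets have frequency $\mu$ and initial radius comparable to $Rr$. We consider two choices:
\[
\text{Case I:}\quad R=1,\quad\mu=\frac\Lambda r;\qquad\qquad
\text{Case II:}\quad R=\frac1{\Lambda r},\quad\mu=\frac1{\Lambda r^2}.
\]
Case I is used for potentials and Case II for first order terms. In both cases
\begin{equation}\label{both}
\mu r\geq\Lambda,\qquad\mu r^2\leq\Lambda^{-1},\qquad1\leq R\leq(\Lambda r)^{-1}.
\end{equation}
Put $w=\Lambda^{-2}\mu^{-1}$. By a \emph{tube} over a time interval $J$ we mean a set
\[
\{(x,t):t\in J,\ |x-x(t)|\leq(R+1)r\},
\]
where $x(t)$ is affine with speed $2\mu$.

\begin{prop}\label{packet}
There are constants $\gamma,\eta>0$ with the following property.
Let $\Lambda$ be large, $\frac12\leq a\leq1-5\ell$, $\frac13\leq|x_*|\leq a$, $t_*\in\R$ and $1\leq T\leq L^7$.
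Then there are smooth functions $b,f,k,d,e$ on $\R^{n+1}$, vanishing for $|t-t_*|\geq2/\mu$, such that
\[
Pb=f+k+d+e
\]
and the following hold.
\begin{itemize}
\item[(a)] $[b]_{r^5}\leq Cr^{-n}$. Moreover $|b|\geq r^n$ when $|x-x_*|\leq\Lambda^{-2}$ and $|t-t_*|\leq w$.
\item[(b)] $d$ is supported in $|x|\leq\frac14$, $|d|\leq r^{-n-3}$, and
\[
[e]_{r^5}+[b]_{r^5,\{|x|\geq a+4\ell\}}\leq e^{-\Lambda^{1/6}}.
\]
\item[(c)] $f$ is supported in the shell $a+\ell\leq|x|\leq a+3\ell$. We have $[f]_{r^5}\leq Cr^{-2}e^{-\gamma T}$,
and $|b|\leq Ce^{-\gamma T}$ on $\supp f$.
\item[(d)] $k$ is supported in a tube contained in the same shell, over an interval $J$ of length $Tr^2$.
The distance from $J$ to the time projection of $\supp f$ is at least $\eta r^2$. On the tube,
\[
\min\{|b|,\mu^{-1}|\nabla b|\}\geq c\,(e^{-\gamma T}+r^2|k|).
\]
\end{itemize}
\end{prop}

Here $f$ is the seed, $k$ amplifies the packet, $d$ disposes of it, and $e$ is a negligible tail.
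The pause between $f$ and $k$ is essential: it allows us to remove the seed later without disturbing the amplification.

We first construct the packet at rest and at unit scale, in variables $(y,s)$.
Fix a Gevrey bump $g\geq0$ supported in $|y|\leq1$ with integral $1$, and write $F_R=F*1_{\{|y|\leq R\}}$ for convolution in $y$.

\begin{lem}\label{block}
There are constants $\gamma,\eta,T_0>0$ such that the following holds for all $T,R\geq1$.
There are cutoffs $\chi^-(s)$ and $\chi^+(s)$, with uniform Gevrey bounds and supported in $[-T-T_0-1,-T-\eta]$ and $[-T,0]$ respectively,
and a smooth function $B$ vanishing for $s\leq-T-T_0-1$, such that
\begin{equation}\label{Beq}
(i\partial_s+\Delta)B=-(\chi^-+\chi^+)e^{(\gamma+i)s}g,
\end{equation}
\begin{equation}\label{Bup}
|\partial^\alpha B(y,s)|\leq C^{1+|\alpha|}(|\alpha|!)^2e^{\gamma\min(s,0)}
\exp\Big(-c\Big(\frac{|y|}{1+s_+}\Big)^{1/4}\Big),
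\end{equation}
and
\begin{align}
|B_R|&\geq ce^{\gamma s}&&\text{if }-T\leq s\leq0,\ |y|\leq R+1,\label{low1}\\
|B_1|&\geq cs^{-n/2}&&\text{if }s\geq C,\ |y|\leq cs,\label{low2}\\
|B_R|&\geq1/4&&\text{if }s\geq0,\ |y|\leq R/2,\ R\geq C(1+s)^2.\label{low3}
\end{align}
\end{lem}

\begin{proof}
We begin with the bound
\begin{equation}\label{free}
|\partial_y^\beta e^{i\sigma\Delta}g(y)|\leq C^{1+|\beta|}(|\beta|!)^2\exp\Big(-c\Big(\frac{|y|}{1+\sigma}\Big)^{1/3}\Big),\qquad\sigma\geq0.
\end{equation}
The Fourier transform of $g$ is entire and satisfies $|\widehat g(\zeta)|\leq Ce^{|{\rm Im}\,\zeta|-c|\zeta|^{1/2}}$.
Apply Cauchy's inequality to $\xi^\beta e^{-i\sigma\xi\cdot\xi}\widehat g(\xi)$ on discs of radius $(1+\sigma)^{-1}(1+|\xi|)^{-1}$,
where the exponential factor stays bounded. Integrating in $\xi$ gives, for each coordinate $y_l$ and each $m\geq0$,
\[
|y_l^m\partial_y^\beta e^{i\sigma\Delta}g|\leq C^{1+m+|\beta|}(m!)^3(|\beta|!)^2(1+\sigma)^m.
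\]
Optimizing in $m$ proves \eqref{free}. In particular $\|e^{i\sigma\Delta}g\|_{L^1}\leq C(1+\sigma)^n$.

Let $\psi^\gamma=(1-i\gamma-\Delta)^{-1}g$. The function $\psi^0$ is everywhere positive and has integral $1$.
Define $c_0\in(0,\frac14]$ by $4c_0=|\{|y|\leq1\}|\min_{|y|\leq3}\psi^0$.
If $|y|\leq R+1$, then the ball of radius $R$ about $0$ contains a unit ball whose center is within distance $2$ of $y$.
Hence $\psi^0_R(y)\geq4c_0$. Fix $\gamma\in(0,1)$ so small that $\|\psi^\gamma-\psi^0\|_{L^1}\leq c_0$.

Choose $\chi^-$ equal to $1$ on $[-T-T_0,-T-2\eta]$ and $\chi^+$ equal to $1$ on $[-T+\eta,-\eta]$.
With $\chi=\chi^-+\chi^+$, define
\[
B(\cdot,s)=i\int_0^\infty\chi(s-\sigma)e^{(\gamma+i)(s-\sigma)}e^{i\sigma\Delta}g\,d\sigma.
\]
Duhamel's formula gives \eqref{Beq}. If $\chi$ is replaced by $1$, the integral equals $e^{(\gamma+i)s}\psi^\gamma$.
For $-T\leq s\leq0$, the function $1-\chi(s-\sigma)$ vanishes for all $\sigma\in[0,T_0]$ outside a set of measure $4\eta$. Therefore
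\begin{equation}\label{close}
\|B(\cdot,s)-e^{(\gamma+i)s}\psi^\gamma\|_{L^1}\leq C(\eta+e^{-\gamma T_0/2})e^{\gamma s}\leq c_0e^{\gamma s},
\end{equation}
once $\eta$ is fixed small and $T_0$ large. This gives \eqref{low1} with the constant $2c_0$.

To prove \eqref{Bup}, let the $s$-derivatives fall on the scalar factor and use \eqref{free}.
Only $\sigma=s_++\lambda$ with $\lambda\geq0$ contributes, and $1+\sigma\leq(1+s_+)(1+\lambda)$.
With $Y=|y|/(1+s_+)$, it remains to observe that
\[
\int_0^\infty\exp\big(-\gamma\lambda-c(Y/(1+\lambda))^{1/3}\big)\,d\lambda\leq Ce^{-cY^{1/4}},
\]
as is seen by splitting the integral at $\lambda=Y^{1/4}$.

For $s\geq0$ the function $B$ is a free solution. Thus $\mathfrak m=\int B\,dy$ is constant there, and $|\mathfrak m|\geq1/2$ by \eqref{close}.
In the range of \eqref{low3}, the bound \eqref{Bup} gives
\[
|B_R-\mathfrak m|\leq\int_{|y'|\geq R/2}|B(y',s)|\,dy'\leq\frac14.
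\]
Finally,
\[
|B_1(y,s)|=(4\pi s)^{-n/2}\bigg|\int e^{-iy\cdot y'/2s+i|y'|^2/4s}B_1(y',0)\,dy'\bigg|.
\]
By \eqref{Bup}, this integral differs from $\mathfrak m|\{|y|\leq1\}|$ by at most $C(1+|y|)/s$. This proves \eqref{low2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{packet}]
Let $\nu=x_*/|x_*|$ and $\xi=-\mu\nu$. Put
\[
x(t)=\lambda(t)\nu,\qquad\lambda(t)=a+2\ell-2\mu(t-t_0),
\]
where $t_0$ is chosen so that $x(t_*)=x_*$. Thus $\ell/\mu\leq t_*-t_0\leq1/(2\mu)$. Define
\[
b_0(x,t)=e^{i(\xi\cdot x-\mu^2t)}B_R(y,s),\qquad y=\frac{x-x(t)}r,\quad s=\frac{t-t_0}{r^2}.
\]
By Galilean invariance and \eqref{Beq}, $Pb_0=f+k$, where
\[
(f,k)=-r^{-2}e^{i(\xi\cdot x-\mu^2t)}e^{(\gamma+i)s}g_R(y)\,\big(\chi^-(s),\chi^+(s)\big).
\]
Let $\kappa$ be a cutoff on $\R$ which vanishes on $(-\infty,0]$ and equals $1$ on $[\frac18,\infty)$.
Let $\zeta(x)$ be a cutoff supported in $|x|\leq\frac14$ which equals $1$ for $|x|\leq\frac15$. Set
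\[
b=\kappa(\lambda(t))b_0,\qquad d=-2i\mu\kappa'(\lambda(t))\zeta b_0,\qquad e=-2i\mu\kappa'(\lambda(t))(1-\zeta)b_0.
\]

By \eqref{both}, the center $x(t)$ moves by at most $CL^7/\Lambda$ while $-T-T_0-1\leq s\leq0$, and $(R+1)r\leq2/\Lambda$.
Both quantities are much smaller than $\ell$. This gives $Pb=f+k+d+e$ and all the statements about supports,
with $J=\{-T\leq s\leq0\}$. It also shows that $0\leq\lambda(t)\leq a+3\ell$ and $s\leq1/(\mu r^2)$ on $\supp b$.

Each derivative in $(x,t)$ costs at most a factor $Cr^{-4}$ from the phase and the change of variables.
Since $R\leq1/r$, the bound \eqref{Bup} gives the upper bounds for $b$ in (a) and for $d$ in (b).
On $\supp e$, and on the part of $\supp b$ where $|x|\geq a+4\ell$, we have $|x-x(t)|\geq\ell$. Hence
\[
\frac{|y|-R}{1+s_+}\geq\frac{\ell\mu r}4\geq\frac{\Lambda^{3/4}}4.
\]
So \eqref{Bup} gains the factor $\exp(-c\Lambda^{3/16})$ there, which proves (b).

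For $s\leq0$, integration of \eqref{Bup} gives $|B_R|+|\nabla B_R|\leq Ce^{\gamma s}$.
Also $0\leq g_R\leq1$, with Gevrey bounds independent of $R$. This proves (c).
On the tube we have $r^2|k|\leq e^{\gamma s}$, while \eqref{low1} gives $|b|\geq ce^{\gamma s}$ and
$|\nabla b|\geq(c\mu-C/r)e^{\gamma s}$. Since $\mu r\geq\Lambda$, we obtain (d).

It remains to prove the lower bound in (a). On the set in question, $\kappa(\lambda(t))=1$,
\[
|y|\leq\frac3{\Lambda^2r}\qquad\text{and}\qquad\frac{\ell}{2\mu r^2}\leq s\leq\frac1{\mu r^2}.
\]
In Case I, $s$ is large, $s\leq1/r$ and $|y|/s\leq6\Lambda^{-3/4}$, so \eqref{low2} applies.
In Case II, $|y|\leq R/2$ and $s\leq\Lambda$, so \eqref{low3} applies.
\end{proof}

\section{The iteration}\label{sec4}

The following result contains all our examples. We write $r_j,\mu_j,\theta_j,L_j,\ell_j$ for the quantities attached to $\Lambda_j$,
and we put $D=2n+9$.

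\begin{thm}\label{main}
Consider either Case I or Case II. Let $\Lambda_0$ be large and $\Lambda_{j+1}=\Lambda_j'$.
There are $U\in C^\infty(\R^n\times\T)$, supported in $|x|\leq1$ with $|U|\geq1/2$ for $|x|\leq1/4$,
sets $E_j\subset\{|x|\leq1\}\times\T$, and a constant $C_0$ such that
\begin{equation}\label{final}
|PU|\leq C_0|U|+C\sum_{j\geq0}r_j^{-2}1_{E_j}\min\{|U|,\mu_j^{-1}|\nabla U|\}.
\end{equation}
Each $E_j$ is a union of at most $\Lambda_j^D$ tubes with parameter $\Lambda_j$.
Their time intervals have length at most $L_j^7r_j^2$ and mutual distance at least $\Lambda_j^{-D}$.
\end{thm}

We keep track of two errors of different sizes. Write $\sigma_1=\theta$ and $\sigma_2=\theta^4$.

\begin{defn}
A \emph{state} of level $\Lambda$ and radius $a$ is a triple $(u,F_1,F_2)$ of smooth functions on $\R^n\times\T$ with the following properties.
The function $u$ is supported in $|x|\leq a$. The supports of $F_1$ and $F_2$ are disjoint and lie in $\frac13\leq|x|\leq a$. For $\nu=1,2$,
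\[
[F_\nu]_{\Lambda^{-2}}\leq\sigma_\nu\qquad\text{and}\qquad|u|\leq\sigma_\nu\ \text{ on }\supp F_\nu.
\]
\end{defn}

\begin{prop}\label{step}
Let $\Lambda$ be large, and let $(u,F_1,F_2)$ be a state of level $\Lambda$ and radius $a\in[\frac12,1-5\ell]$,
with $|u|\geq\frac12$ for $|x|\leq\frac14$. There is a state $(u',F_1',F_2')$ of level $\Lambda'$ and radius $a+5\ell$ such that
\begin{equation}\label{stepeq}
Pu'-F_1'-F_2'=Pu-F_1-F_2+H+K,
\end{equation}
where the following hold.
\begin{itemize}
\item[(a)] $[u'-u]_{r^6}\leq\theta^{1/2}$.
\item[(b)] $|u'-u|+|\nabla(u'-u)|\leq\theta^3$ at all times whose distance from the time projection of $\supp F_1$ is at least $r$.
\item[(c)] On $\supp H$ we have $|u'|\geq\theta^4$ and $|H|\leq r|u'|$.
\item[(d)] $K$ is supported in a union $E$ of tubes as in Theorem \ref{main}, and on $E$
\[
\min\{|u'|,\mu^{-1}|\nabla u'|\}\geq c\,\big((\theta')^2+r^2|K|\big).
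\]
The time projections of $E$ and $\supp F_1'$ are at distance at least $r'$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1: concentrating the errors.}
Use a partition of unity in $x$ at scale $c\Lambda^{-2}$ to split $F_1$ and $F_2$ into pieces $F^1,\dots,F^N$, where $N\leq C\Lambda^{2n}$.
If $F^i$ comes from $F_\nu$, we say that it has type $\nu$. It is supported in $\supp F_\nu\cap\{|x-x_i|\leq\Lambda^{-2}\}$
for some $x_i$ with $\frac13\leq|x_i|\leq a$, and $[F^i]_{\Lambda^{-3}}\leq C\sigma_\nu$.

Fix $h$ as in Proposition \ref{conc}, and apply that proposition to $F^i$ with $\tau=ih/N$ and $w=\Lambda^{-2}\mu^{-1}$. We obtain
\[
F^i+Pv_i=g_i+e_i,
\]
where $g_i$ is supported in the windows $|t-t_{il}|\leq w$ with centers $t_{il}=(l+i/N)h$.
There are at most $\Lambda^D$ centers $t_{il}$ in $\T$, and their mutual distance is at least $2\Lambda^{-D}$.

\emph{Step 2: adding the packets.}
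For each pair $(i,l)$ whose window meets the time projection of $\supp F^i$, take the packet $b$ of Proposition \ref{packet}
with $(x_*,t_*)=(x_i,t_{il})$, and regard it as a function on $\R^n\times\T$.
If $F^i$ has type $\nu$, we give $b$ the amplitude $A_b$ and the parameter $T_b$ defined by
\[
A_b=r^{-n-5}\sigma_\nu,\qquad A_be^{-\gamma T_b}=(\theta')^2.
\]
Then $1\leq T_b\leq CL^6\leq L^7$, as required.
Since $2/\mu$ is much smaller than $\Lambda^{-D}$, different packets live at disjoint times.
Write $Pb=f_b+k_b+d_b+e_b$, and let $E$ be the union of the tubes of the packets.

\emph{Step 3: the new state.}
Let $\chi(x)$ be a cutoff which equals $1$ for $|x|\leq a+4\ell$ and $0$ for $|x|\geq a+5\ell$. Put
\[
\widetilde u=u+\sum_iv_i+\sum_bA_bb,\qquad e^*=\sum_ie_i+\chi\sum_bA_be_b,
\]
\[
H=\sum_ig_i+\sum_bA_bd_b,\qquad K=\sum_bA_bk_b,\qquad F_1'=\sum_bA_bf_b.
\]
The support properties show that
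\[
\chi P\widetilde u=Pu-F_1-F_2+H+K+F_1'+e^*.
\]
Let $v^*$ be the solution of $Pv^*=e^*$ from Lemma \ref{solve}, and define
\[
u'=\chi(\widetilde u-v^*),\qquad F_2'=(1-\chi)e^*+[P,\chi](\widetilde u-v^*).
\]
Then \eqref{stepeq} holds. By Propositions \ref{conc} and \ref{packet}(b),
\begin{equation}\label{tiny}
[e^*]_{r^5}+[v^*]_{r^5/4}+[\widetilde u]_{r^5,\{|x|\geq a+4\ell\}}\leq r^{-C}e^{-\Lambda^{1/6}}\leq(\theta')^5.
\end{equation}

The function $F_2'$ is supported in $a+4\ell\leq|x|\leq a+5\ell$.
Since $(\Lambda')^{-2}=r^6$, it follows from \eqref{tiny} and \eqref{gev} that $[F_2']_{(\Lambda')^{-2}}\leq(\theta')^4$,
and that $|u'|\leq(\theta')^4$ on this shell.

The function $F_1'$ is supported in $a+\ell\leq|x|\leq a+3\ell$.
In this shell $u$ and the $v_i$ vanish, so $u'=A_bb-v^*$ during the lifetime of the packet $b$.
Proposition \ref{packet}(c) gives $[F_1']_{r^6}\leq Cr^{-2}(\theta')^2\leq\theta'$, and $|u'|\leq C(\theta')^2\leq\theta'$ on $\supp F_1'$.
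Thus $(u',F_1',F_2')$ is a state of level $\Lambda'$.

\emph{Step 4: the estimates.}
We have
\[
u'-u=\sum_iv_i+\chi\sum_bA_bb-\chi v^*.
\]
In the norm $[\,\cdot\,]_{r^6}$, the terms of type $\nu$ contribute at most $r^{-C}\sigma_\nu$, and the last term at most $C(\theta')^5$.
By \eqref{scales} this proves (a). The terms of type $1$ vanish at the times considered in (b), because $w+2/\mu<r$.
The remaining terms have $C^1$ norm at most $r^{-C}\theta^4\leq\theta^3$, which proves (b).

For (c), first let $|x|\leq\frac14$. There $|u'|\geq\frac14$ by (a), and $|H|\leq r^{-C}\theta$.
Any other point of $\supp H$ lies in $\supp g_i$ for exactly one $i$, say of type $\nu$.
At such a point exactly one packet is present, and $|A_bb|\geq r^{-5}\sigma_\nu$ by Proposition \ref{packet}(a).
The point belongs to $\supp F_\nu$, so $|u|\leq\sigma_\nu$ there and all the $v_{i'}$ of the other type vanish.
Hence the terms of $u'$ other than $A_bb$ add up to at most $CN\sigma_\nu\leq r^{-1}\sigma_\nu$. Consequently
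\[
|u'|\geq\tfrac12r^{-5}\sigma_\nu\geq\theta^4,\qquad|H|=|g_i|\leq Cr^{-3}\sigma_\nu\leq r|u'|.
\]

Finally, on the tube of a packet $b$ we have $u'=A_bb-v^*$, and $|v^*|+|\nabla v^*|\leq(\theta')^4$ by \eqref{tiny}.
So (d) follows from Proposition \ref{packet}(d) and the inequality $\eta r^2\geq r'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first construct a state of level $\Lambda_0$ and radius $\frac12$.
Let $\lambda=\lfloor\Lambda_0^{1/2}\rfloor$, and let $\Gamma$ be the decaying fundamental solution of $\lambda^2-\Delta$,
multiplied by a constant so that $\Gamma=1$ on $|x|=\frac14$. It is positive and radially decreasing.
By the usual Bessel asymptotics, $\Gamma\leq Ce^{-\lambda/8}$ for $|x|\geq\frac38$.
Interior estimates for the harmonic function $\Gamma(x)\cos(\lambda x_{n+1})$ then give
\[
|\partial^\alpha\Gamma|\leq C^{1+|\alpha|}|\alpha|!\,e^{-\lambda/8}\qquad\text{for }|x|\geq\tfrac25.
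\]
Let $\phi$ be a smooth function with $\phi=\Gamma$ for $|x|\geq\frac14$ and $\phi\geq1$ for $|x|\leq\frac14$.
Let $\chi$ be a cutoff which equals $1$ for $|x|\leq\frac25$ and $0$ for $|x|\geq\frac12$. Set
\[
u_0=e^{i\lambda^2t}\chi\phi,\qquad F_{1,0}=0,\qquad F_{2,0}=e^{i\lambda^2t}[\Delta,\chi]\phi.
\]
This is a state when $\Lambda_0$ is large, because $e^{-\lambda/8}$ is much smaller than $\theta_0^4$.
The function $G=Pu_0-F_{2,0}$ is bounded and supported in $|x|\leq\frac14$.

Take $\Lambda_0$ so large that $5\sum\ell_j\leq\frac12$ and $\sum\theta_j^{1/2}\leq\frac12$.
Then Proposition \ref{step} can be applied indefinitely. It produces states $(u_j,F_{1,j},F_{2,j})$ and objects $H_j$, $K_j$, $E_j$,
the latter arising in the passage from $u_j$ to $u_{j+1}$.
By (a) and \eqref{scales}, the $u_j$ converge in every $C^m$ to a function $U$.
This function is supported in $|x|\leq1$, and $|U|\geq\frac12$ for $|x|\leq\frac14$.
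Since $F_{\nu,j}\to0$ uniformly,
\[
PU=G+\sum_{j\geq0}(H_j+K_j).
\]
We check that later corrections preserve the lower bounds of each step.

First, $|U-u_{j+1}|\leq\sum_{i>j}\theta_i^{1/2}\leq\frac12\theta_j^4$. Hence (c) gives $|H_j|\leq2r_j|U|$.

Next, on $E_j$ the last assertion of (d) allows us to apply (b) to $u_{j+2}-u_{j+1}$.
By (a), the subsequent corrections have total $C^1$ norm at most $\sum_{i\geq j+2}Cr_i^{-6}\theta_i^{1/2}\leq\theta_{j+1}^3$. Thus
\[
|U-u_{j+1}|+|\nabla(U-u_{j+1})|\leq2\theta_{j+1}^3\qquad\text{on }E_j.
\]
This is negligible compared with the lower bound $c\theta_{j+1}^2$ in (d). Therefore
\[
|K_j|\leq Cr_j^{-2}1_{E_j}\min\{|U|,\mu_j^{-1}|\nabla U|\}.
\]
Since $|G|\leq2(\sup|G|)|U|$, we obtain \eqref{final}.
\end{proof}

\section{Singular potentials}\label{sec5}

In this section we use Case I. By Theorem \ref{main}, $U$ satisfies \eqref{ineq} with
\begin{equation}\label{V}
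V=C_01_{\{|x|\leq1\}}+C\sum_{j\geq0}V_j,\qquad V_j=r_j^{-2}1_{E_j}.
\end{equation}
At each time, $E_j$ is either empty or a single ball of radius $2r_j$ which moves with speed $2\Lambda_j/r_j$.
The small size of the tubes gives (i), and their speed gives (ii) and (iii).

\begin{proof}[Proof of Theorem \ref{thm2}]
When estimating a single $V_j$ we omit the index from the parameters.

(i) We have
\[
\|V_j\|_{L^p(\T;L^q)}\leq Cr^{n/q-2}(\Lambda^DL^7r^2)^{1/p}.
\]
This is summable in $j$ when $2/p+n/q>2$, because $\Lambda^C\leq r^{-1}$ eventually for every $C$.

(ii) By H\"older's inequality we may assume that $\beta=n+2-2p$ lies in $(0,1]$.
For $\varrho\leq1$ put $I=\varrho^{-\beta}\int_{Q_\varrho}V_j^p$.
Suppose first that $2\varrho^2<\Lambda^{-D}$, so that $Q_\varrho$ meets at most one tube.
If $\varrho\leq r$, the moving ball meets the base of $Q_\varrho$ for a time at most $Cr^2/\Lambda$. Hence
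\[
I\leq C(\varrho/r)^{2p-2}\Lambda^{-1}\leq C\Lambda^{-1}.
\]
If $\varrho\geq r$, this time is at most $Cr^2\min\{\varrho/(r\Lambda),L^7\}$. Hence
\[
I\leq C(r/\varrho)^\beta\min\{\varrho/(r\Lambda),L^7\}\leq C\Lambda^{-\beta}L^7.
\]
For the remaining values of $\varrho$, the total volume of the tubes gives $I\leq\Lambda^Cr^\beta$.
Thus $\sum_j\|V_j\|_{\mathcal L^p,1}<\infty$.
Each term in \eqref{V} is bounded, so its norm $\|\cdot\|_{\mathcal L^p,\delta}$ tends to $0$ with $\delta$. This proves (ii).

(iii) In the same way it suffices to show that $\sum_j\|V_j\|_{\mathcal K,1}<\infty$. Fix $(x,t)$.
At most one tube has its time interval at distance less than $\Lambda^{-D}/2$ from $t$.
Enlarge its ball to a slab of width $4r$ perpendicular to the motion, and use
\[
\int_0^\infty(4\pi\tau)^{-1/2}e^{-(z-v\tau)^2/4\tau}\,d\tau=\frac{e^{(zv-|zv|)/2}}{|v|}\leq\frac1{|v|}
\]
with $|v|=2\Lambda/r$. This tube therefore contributes at most $C/\Lambda$.
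On the other tubes the heat kernel is at most $\Lambda^C$, so together they contribute at most $\Lambda^Cr^n$.

(iv) If $V(x,t)>\lambda$ with $\lambda$ large, then $(x,t)\in E_j$ for some $j$ with $r_j^{-2}\geq c\lambda$.
For fixed $t$, the set of such $x$ has measure at most $C\lambda^{-n/2}$.
\end{proof}

To obtain compact support in time we apply a lens transform.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $U$ and $V$ be as in Theorem \ref{thm2}. For $|t|<1$ put
\[
\varrho(t)=\sqrt{1-t^2},\qquad\tau(t)=\operatorname{artanh}t,
\]
so that $\dot\tau=\varrho^{-2}$, $\ddot\varrho=-\varrho^{-3}$ and $\varrho=1/\cosh\tau$. Define
\[
u(x,t)=m(x,t)\,U(x/\varrho,\tau),\qquad m=e^{-\tau^2}\varrho^{-n/2}e^{i\dot\varrho|x|^2/4\varrho},
\]
and set $u=0$ for $|t|\geq1$. This nonzero function is supported in $|x|^2+t^2\leq1$.
Each of its derivatives is $O(e^{C|\tau|-\tau^2})$, so $u\in C_0^\infty(\R^{n+1})$. A direct computation gives
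\[
Pu=\varrho^{-2}m\,(PU)(x/\varrho,\tau)+\Big(\frac{|x|^2}{4\varrho^4}-\frac{2i\tau}{\varrho^2}\Big)u.
\]
Thus $u$ satisfies \eqref{ineq} with the potential
\[
\widetilde V(x,t)=\varrho^{-2}\big(V(x/\varrho,\tau)+(1+2|\tau|)1_{\{|x|\leq\varrho\}}\big),\qquad|t|<1,
\]
extended by zero. Since $dt=\varrho^2d\tau$,
\[
\|\widetilde V\|_{L_t^pL_x^q}\leq
C\Big\|(\cosh\tau)^{2-2/p-n/q}\big(\|V(\cdot,\tau)\|_{L^q}+1+|\tau|\big)\Big\|_{L^p(\R,d\tau)}.
\]
When $2/p+n/q>2$ the first factor decays exponentially. The norm is then finite, by (i) and the periodicity of $V$.
\end{proof}

\section{First order terms}\label{sec6}

A packet of frequency $\mu$ turns a first order coefficient $W$ into a potential of size $\mu W$.
Since $\mu$ may be arbitrarily large, a moderately large $W$ acting for a very short time is enough to amplify it.

\begin{proof}[Proof of Theorem \ref{thm3}]
Apply Theorem \ref{main} in Case II, where $r_j^{-2}\mu_j^{-1}=\Lambda_j$.
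Let $I_j\subset\T$ be the time projection of $E_j$. Then \eqref{final} gives
\[
|PU|\leq C_0|U|+W(t)|\nabla U|,\qquad W=C\sum_{j\geq0}\Lambda_j1_{I_j}.
\]
Since $|I_j|\leq\Lambda_j^DL_j^7r_j^2\leq r_j$, we have
\[
\|W\|_{L^p(\T)}\leq C\sum_{j\geq0}\exp(L_j-L_j^2/p)<\infty
\]
for every $1\leq p<\infty$.
\end{proof}

\begin{rem}\label{bdd}
The range $p<\infty$ is optimal, by a standard argument.
Let $U$ be smooth on $\R^n\times\T$ and compactly supported in $x$, and put $v=e^{\lambda|x|^2}U$.
The commutator of the symmetric and antisymmetric parts of $e^{\lambda|x|^2}Pe^{-\lambda|x|^2}$ equals $-8\lambda\Delta+32\lambda^3|x|^2$.
Together with $n\|v\|_2^2\leq2\|\nabla v\|_2\|xv\|_2$, this gives
\[
\lambda^2\|e^{\lambda|x|^2}U\|_2^2+\lambda\|e^{\lambda|x|^2}\nabla U\|_2^2\leq C\|e^{\lambda|x|^2}PU\|_2^2.
\]
If $|PU|\leq C(|U|+|\nabla U|)$, a large $\lambda$ shows that $U=0$.
\end{rem}

\section{Concluding remarks}\label{sec7}

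The potentials $Pu/u$ of our examples are complex, since the amplification of a packet does not conserve mass.
This is the setting of the positive theorems quoted in the introduction.
We do not know whether real examples exist in the same range.

On the critical line, Theorem \ref{thm2}(iv) shows that a bound in $L_t^\infty L_x^{n/2,\infty}$ does not suffice without smallness.
We have not proved the same for the strong space $L_t^\infty L_x^{n/2}$,
because tubes of arbitrarily many generations may be active at the same time.

Finally, the construction depends on potentials that act only for short times.
It says nothing about potentials with a small time-independent majorant, as in \cite{S2}.
It does show that the supremum in time used there cannot be replaced by a parabolic average of Fefferman-Phong or Kato type.

\end{document}
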